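\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def \R {\mathbb{R}}
\def \F {\mathbb{F}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \CC {\mathcal{C}}
\def \LL {\mathcal{L}}
\def \PSD {\mathcal{S}_+}
\def \a {\alpha}
\def \g {\gamma}
\def \D {\Delta}
\def \l {\lambda}
\def \s {\sigma}
\def \Om {\Omega}
\def \etc {,\ldots,}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\left \| #1 \right \|}

\title[Explicit bodies far from all small lifts]{Explicit convex bodies which are hardest to approximate by semidefinite lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

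\begin{abstract}
For any $n \le N$, we construct an explicit unconditional polytope in $\R^n$ whose Banach--Mazur distance to every projection of a section of the cone of $N \times N$ positive semidefinite matrices is at least
\[
  c \sqrt{\frac{n}{\log N}} \cdot \log^{-3/2} \left( 2+\frac{n}{\log N} \right).
\]
Up to the logarithmic factor, no symmetric convex body is harder to approximate.

We also construct a non-symmetric convex body with a polynomial time membership oracle for which this distance is at least $cn/\log N$. This is the largest possible order for any convex body.
\end{abstract}

\maketitle

\section{Introduction}

Barvinok and Veomett \cite{BV} proposed to measure the complexity of a convex body by the cost of testing membership in a good approximation to it. The main supply of such approximations comes from linear and semidefinite programming. Let $\PSD^N$ be the cone of $N \times N$ positive semidefinite matrices. A \emph{spectrahedral shadow of size $N$} is a set $Q=\pi(\PSD^N \cap \LL)$, where $\LL$ is an affine subspace and $\pi$ is an affine map. This representation is called a lift of $Q$. Taking diagonal matrices, one obtains all projections of sections of a simplex with $N$ vertices. For a convex body $K \subset \R^n$, set
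\[
  d_N(K)=\inf \{ d \ge 1 \mid K \subset Q \subset dK+v \},
\]
where $v \in \R^n$, and $Q$ runs over compact spectrahedral shadows of size $N$. This is the Banach--Mazur distance from $K$ to the class of such shadows.

Two questions about lifts are raised in \cite[Section 4.7]{BV}. How well can an arbitrary body be approximated? And how can one prove that a \emph{given} body has no small lift?

For the first question, polytopes with $N$ vertices provide upper bounds. If $N \ge n^2$ and $u=2+n/\log N$, then
\begin{equation} \label{eq: upper}
  d_N(K) \le C\sqrt{u \log u} \ \text{ for symmetric } K,
  \qquad
  d_N(K) \le Cu \ \text{ for all } K,
\end{equation}
see \cite{Ba} and \cite{BCH, Na} respectively. Litvak, Rudelson and Tomczak-Jaegermann \cite{LRT} proved that some symmetric body is at distance at least $c\sqrt{n/\log N}$ from all projections of sections of the $N$-dimensional simplex. Rudelson \cite{Ru} proved that some unconditional body, i.e., a body invariant under sign changes of the coordinates, is at distance at least
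\begin{equation} \label{eq: Rudelson}
  c \left( \frac{n}{\log N} \right)^{1/4} \log^{-1} \left( \frac{n}{\log N} \right)
\end{equation}
from them. Both proofs compare the metric entropy of two classes of bodies, so they do not identify any hard body. For the approximation of non-symmetric bodies by polytopes with few vertices or facets, see \cite{HR}.

The second question is the subject of the theory of extended formulations, which began with \cite{Ya}. The cut and matching polytopes in dimension $n$ have no exact linear lifts of size $\exp(c \sqrt{n})$ \cite{FMPTW, Ro}, and for certain independent set polytopes the bound is $\exp(cn/\log n)$ \cite{GJW}. Approximation of the clique problem by linear programs is treated in \cite{BFPS, BM}. The first superpolynomial bounds for semidefinite lifts of explicit polytopes are due to Lee, Raghavendra and Steurer \cite{LRS}. Recently, an exponential bound was obtained for exact semidefinite lifts of the perfect matching polytope \cite{OAI}. Also, Kothari and Lin \cite{KL} showed that for a large class of constraint satisfaction problems in $n$ variables, beating a random assignment by a fixed constant requires semidefinite programs of size $\exp(\tilde{\Om}(n))$. To our knowledge, no explicit body was known for which $d_N(K)$ comes close to \eqref{eq: upper}.

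Our main result provides such a body, and this body is unconditional.

\begin{theorem} \label{thm: explicit}
Let $2 \le n \le N$. There is an explicit unconditional polytope $K \subset \R^n$ such that
\[
  d_N(K) \ge c \sqrt{\frac{n}{\log N}} \cdot \log^{-3/2} \left( 2+\frac{n}{\log N} \right),
\]
where $c>0$ is an absolute constant.
\end{theorem}

Apart from a Cartesian factor which is a cube, $K$ is the unit ball of the norm
\begin{equation} \label{eq: code norm}
  \norm{x}_{\CC}=\max_{\s \in \CC} \sum_{i=1}^m |x_{i,\s_i}|, \qquad x \in \R^{m \times q},
\end{equation}
where $\CC \subset \F_q^m$ is the set of all sequences satisfying some linear recurrence of order $s$. The prime $q$ and the numbers $m,s$ are simple functions of $n$ and $N$.

Compared with \eqref{eq: Rudelson}, the theorem raises the exponent $1/4$ to the optimal value $1/2$, covers semidefinite lifts, and replaces the random body by a formula. In particular, for fixed $d \ge 2$ and large $n$, it gives an explicit body which cannot be approximated within the distance $d$ unless $\log N \ge cn/(d^2 \log^3 d)$. A factor $\log^2 u$ remains between Theorem \ref{thm: explicit} and \eqref{eq: upper}, and we do not know how to remove it.

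Lifts were considered in \cite{BV} because they yield efficient membership oracles. One may therefore hope that at least the bodies which possess such oracles are well approximated by small lifts. This is false. We say that the bodies of some family have an \emph{efficient oracle} if membership of a rational point can be decided exactly in time polynomial in $n$ and in the bit length of the point. As in \cite{BV}, preprocessing is not counted: the algorithm may use a table of size polynomial in $n$ which depends only on the body.

\begin{theorem} \label{thm: oracle}
\begin{enumerate}
\item For any $d \ge 2$ there is $c(d)>0$ with the following property. For all large $n$, there is an unconditional convex body $K \subset \R^n$ with an efficient oracle such that $d_N(K) \ge d$ whenever $N \le \exp(c(d) n)$.
\item For any $2 \le n \le N$, there is a convex body $K \subset \R^n$ with an efficient oracle such that
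\[
  d_N(K) \ge \frac{cn}{\log N}.
\]
The polynomial bounding the running time does not depend on $N$.
\end{enumerate}
\end{theorem}

By \eqref{eq: upper}, part (2) is sharp up to an absolute constant for $n^2 \le N \le e^n$. Thus, a computationally simple body can be as far from all small lifts as any convex body whatsoever.

Both theorems follow from an inequality which holds in every normed space with a small lift. Let $y$ be uniformly distributed in $[q]^m$. A function on $[q]^m$ has degree at most $k$ if it is a sum of functions each depending on at most $k$ coordinates. Call a random vector $\xi \in [q]^m$ \emph{$k$-admissible} if
\begin{equation} \label{eq: admissible}
  \E \phi(\xi)^2 \le 2 \E \phi(y)^2 \quad \text{for all real } \phi \text{ of degree at most } 2k.
\end{equation}
For instance, this holds if the coordinates of $\xi$ are uniform and $4k$-wise independent.

\begin{theorem} \label{thm: comparison}
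Let $X$ be a normed space whose unit ball is a spectrahedral shadow of size $N$. Let $q \ge 2$, and let $k$ be an integer with $\log(N+mq) \le k \le m$. For arbitrary maps $x_i: [q] \to X$, set $S(z)=\sum_{i=1}^m x_i(z_i)$. If $t>0$ and
\[
  \P \left( \norm{S(y)} >t \right) \le e^{-9k},
\]
then any $k$-admissible vector $\xi$ satisfies
\[
  \P \left( \norm{S(\xi)} > C t \log \frac{emq}{k} \right) \le e^{-k}.
\]
\end{theorem}

For $\ell_\infty^N$ and for the operator norm, the fact that $O(\log N)$-wise independence controls the norm of a random sum is familiar from the moment method. Theorem \ref{thm: comparison} extends this to all norms defined by semidefinite programs. Its conclusion is stable under equivalent renorming, so it bounds $d_N$ from below. It plays the role for general lifts that the type 2 constant plays for symmetric linear lifts in \cite[Theorem 4.3]{BV}.

\section{Notation and a sketch of the argument}

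We write $[q]$ for an alphabet of $q$ symbols. Expectations and $L_p$ norms of functions on $[q]^m$ refer to the uniform measure. For a matrix-valued function, $\norm{F}_{L_p}=(\E \norm{F}_{HS}^p)^{1/p}$, where $\norm{\cdot}_{HS}$ is the Hilbert--Schmidt norm. The relation $A \preceq B$ means that $B-A$ is positive semidefinite. Logarithms are natural, and $C,c$ stand for positive absolute constants, not necessarily the same at each occurrence.

Fix a real orthonormal basis $\chi_0 \equiv 1, \chi_1 \etc \chi_{q-1}$ of $L_2([q])$. For $\a \in \{0 \etc q-1\}^m$, let $\chi_\a(z)=\prod_i \chi_{\a_i}(z_i)$, and let $|\a|$ be the number of non-zero coordinates of $\a$. Write
\[
  F=\sum_\a \hat{F}(\a) \chi_\a, \qquad F^{\le k}=\sum_{|\a| \le k} \hat{F}(\a) \chi_\a.
\]
Then $F^{\le k}$ is the orthogonal projection of $F$ onto the functions of degree at most $k$. For $0 \le \rho \le 1$, the noise operator is $T_\rho F(z)=\E F(z')$. Here, independently for each $i$, the coordinate $z_i'$ equals $z_i$ with probability $\rho$ and is uniformly resampled otherwise. It is a contraction in $L_2$.

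Affine images and affine sections of a shadow of size $N$ are shadows of size $N$. A Minkowski sum of two such shadows has size $2N$. In particular,
\begin{equation} \label{eq: product}
  d_N(K_1 \times K_2) \ge d_N(K_1),
\end{equation}
so we can always increase the dimension by taking a product with a cube.

For $z \in [q]^m$, let $v_z=\sum_{i=1}^m e_{i,z_i} \in \R^{m \times q}$. The bodies of \cite{Ru} are built from the unconditional convex hull of the indicators of random sets of a fixed density. We replace these indicators by the vectors $v_\s$, where $\s$ runs over a code $\CC$, and pass to the polar body. This leads to the norm \eqref{eq: code norm}. The number $\norm{v_z}_{\CC}$ is the largest number of coordinates in which $z$ agrees with a codeword. It equals $m$ for $z \in \CC$, and if $\CC$ is small, it is much smaller for a random $z$. On the other hand, a small code can support a $k$-admissible vector. By Theorem \ref{thm: comparison}, a norm with a small lift cannot behave in this way.

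To prove Theorem \ref{thm: comparison}, we choose positive semidefinite matrices $B(y)$ certifying that $S(y)$ lies in a ball. Then $T_\rho B(z)$ essentially certifies the same for $\rho S(z)$. To pass from the uniform measure to $\xi$, we need a certificate of low degree, and truncating the expansion of $T_\rho B$ would destroy positivity. Instead, we write $T_\rho B=FF^T$ and truncate $F$. The main step, carried out in Section \ref{sec: roots}, is to construct $F$ with exponentially small high degree part, while $\rho$ is only logarithmically small. We take a matrix square root in one coordinate at a time, store its coefficients in a larger matrix, and control the process by a Schatten norm with exponent close to $1$.

Several ideas come from earlier work. The passage from lifts to matrix factorizations is due to \cite{Ya, FMPTW, GPT}, and their rescaling to \cite{BDP}. Replacing a small factorization by a sum of squares of low degree is the strategy of \cite{LRS}, where it is implemented by entropy maximization. Low degree approximation of semidefinite certificates of a random input appears in \cite{HKP}. The induction in Section \ref{sec: roots} is modeled on the tensorization proof of hypercontractivity. Efficiently decodable codes were used to separate algorithms from low degree tests in \cite{HW, BHJK}.

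\section{Low degree square roots of a matrix-valued function} \label{sec: roots}

Throughout this section, the numbers $p,w,\rho$ satisfy
\begin{equation} \label{eq: parameters}
  1<p \le 2, \qquad w \ge 1, \qquad 0<\rho \le \frac{p-1}{2w^2}.
\end{equation}
We use two standard facts about positive semidefinite matrices: the function $U \mapsto \tr U^p$ is convex, and $U \preceq V$ implies $U^{p-1} \preceq V^{p-1}$. We begin with an inequality of Klein's type.

\begin{lemma} \label{l: Klein}
For any $U,V \in \PSD^r$,
\[
  (p-1) \tr \left[ V^{p-1} (U^{1/2}-V^{1/2})^2 \right]
  \le \tr \left[ U^p-V^p-pV^{p-1}(U-V) \right].
\]
\end{lemma}

\begin{proof}
For $a>0$, we have $a^p \ge a+(p-1) a \log a$ and $a \log a \ge 2a-2\sqrt{a}$. Hence, $a^p-1-p(a-1) \ge (p-1)(\sqrt{a}-1)^2$. By homogeneity and continuity,
\[
  (p-1) b^{p-1} (\sqrt{a}-\sqrt{b})^2 \le a^p-b^p-pb^{p-1}(a-b), \qquad a,b \ge 0.
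\]
Let $U=\sum_i a_i u_i u_i^T$ and $V=\sum_j b_j v_j v_j^T$ be the spectral decompositions. Apply the last inequality to $(a_i,b_j)$, multiply by $\langle u_i,v_j \rangle^2$, and sum over $i,j$. By the cyclicity of the trace, this gives the lemma.
\end{proof}

The next lemma handles one coordinate.

\begin{lemma} \label{l: one coordinate}
Let $B: [q] \to \PSD^r$, and let $G(a)=(T_\rho B(a))^{1/2}$ for $a \in [q]$. Then
\[
  \tr \left( \hat{G}(0)^2+w \sum_{b=1}^{q-1} \hat{G}(b)^2 \right)^p \le \E \tr B^p.
\]
\end{lemma}

\begin{proof}
Set
\[
  V=\E B=\E G^2, \qquad \D=\E G^2-(\E G)^2, \qquad J=\E \tr B^p-\tr V^p \ge 0.
\]
By Parseval's identity, $\D=\sum_{b \ge 1} \hat{G}(b)^2$. The matrix in the statement is therefore $W=V+(w-1)\D$. Since $0 \preceq \D \preceq V$, we have $W \preceq wV$. Convexity and operator monotonicity yield
\begin{equation} \label{eq: W}
  \tr W^p-\tr V^p \le p(w-1) \tr (W^{p-1} \D) \le 2w^2 \tr (V^{p-1} \D).
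\end{equation}
Further,
\[
  \E (G-V^{1/2})^2=\D+(\E G-V^{1/2})^2 \succeq \D.
\]
Apply Lemma \ref{l: Klein} with $U=G(a)^2$ and average over $a$. The linear term vanishes, and we get
\[
  (p-1) \tr (V^{p-1} \D) \le \E \tr \big( \rho B+(1-\rho) V \big)^p-\tr V^p \le \rho J,
\]
where the last step uses convexity again. By \eqref{eq: parameters}, the right hand side of \eqref{eq: W} is at most $J$, as required.
\end{proof}

Lemma \ref{l: one coordinate} holds for matrices of any size, and this allows us to iterate it.

\begin{proposition} \label{prop: square root}
For any $m \ge 0$, $r \ge 1$ and $B: [q]^m \to \PSD^r$, there is a function $F$ on $[q]^m$ with values in $r \times q^m r$ matrices such that
\[
  FF^T=T_\rho B \qquad \text{and} \qquad
  \tr \left( \sum_\a w^{|\a|} \hat{F}(\a)^T \hat{F}(\a) \right)^p \le \E \tr B^p.
\]
\end{proposition}

\begin{proof}
We argue by induction on $m$, for all $r$ simultaneously. For $m=0$, take $F=B^{1/2}$.

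Let $m \ge 1$, and write the points of $[q]^m$ as $(a,y')$ with $a \in [q]$. Set $w_0=1$ and $w_1=\cdots=w_{q-1}=w$. For each $y'$, let $G_{y'}$ be the function of Lemma \ref{l: one coordinate} corresponding to $B(\cdot,y')$. Define a $qr \times r$ matrix and an $r \times qr$ matrix by
\[
  U(y')=\begin{pmatrix} w_0^{1/2} \hat{G}_{y'}(0) \\ \vdots \\ w_{q-1}^{1/2} \hat{G}_{y'}(q-1) \end{pmatrix},
  \qquad
  H(a)=\left( \frac{\chi_0(a)}{w_0^{1/2}} I_r \etc \frac{\chi_{q-1}(a)}{w_{q-1}^{1/2}} I_r \right).
\]
Then $H(a) U(y')=G_{y'}(a)$. Set $B'(y')=U(y') U(y')^T \in \PSD^{qr}$, so that
\begin{equation} \label{eq: contraction}
  H(a) B'(y') H(a)^T=\rho B(a,y')+(1-\rho) \E_{a'} B(a',y').
\end{equation}
The matrices $UU^T$ and $U^T U$ have the same non-zero eigenvalues, and $U^T U$ is the matrix estimated in Lemma \ref{l: one coordinate}. Hence,
\begin{equation} \label{eq: potential}
  \E \tr (B')^p \le \E \tr B^p.
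\end{equation}

Let $F'$ be the function provided by the induction hypothesis for $B'$, and define
\[
  F(a,z')=H(a) F'(z').
\]
The matrix $H(a)$ does not depend on $y'$. Applying the noise operator in the last $m-1$ coordinates to \eqref{eq: contraction}, we obtain
\[
  F(a,z') F(a,z')^T=H(a) \, T_\rho B'(z') \, H(a)^T=T_\rho B(a,z').
\]
Finally, $w_b^{1/2} \hat{F}(b,\a')$ is the $b$-th block of $r$ rows of $\hat{F'}(\a')$. Therefore,
\[
  \sum_\a w^{|\a|} \hat{F}(\a)^T \hat{F}(\a)=\sum_{\a'} w^{|\a'|} \hat{F'}(\a')^T \hat{F'}(\a').
\]
The induction hypothesis and \eqref{eq: potential} complete the proof.
\end{proof}

To pass from the Schatten norm to the trace, we pay a power of the rank. Choosing $p$ close to $1$ makes this loss harmless.

\begin{corollary} \label{cor: tail}
Let $1 \le k \le m$ and $0<\g \le 1/2$. Set
\[
  \Lambda=\log \frac{emq}{k}, \qquad \rho=\frac{\g^2}{2e^2 \Lambda}.
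\]
If $B: [q]^m \to \PSD^r$ satisfies $\tr B \le r$ at every point, then there is a matrix-valued function $F$ such that
\[
  FF^T=T_\rho B \qquad \text{and} \qquad \norm{F-F^{\le k}}_{L_2}^2 \le r^2 \g^k.
\]
\end{corollary}

\begin{proof}
The numbers $p=1+1/\Lambda$, $w=e/\g$ and $\rho$ satisfy \eqref{eq: parameters}. Take $F$ from Proposition \ref{prop: square root}, and set
\[
  R_j=\sum_{|\a|=j} \hat{F}(\a)^T \hat{F}(\a).
\]
Since $0 \preceq w^j R_j \preceq \sum_i w^i R_i$ and $\tr B^p \le r^p$, we have $(\tr R_j^p)^{1/p} \le r w^{-j}$. Each matrix $\hat{F}(\a)$ has $r$ rows. So, for $j>k$, the rank of $R_j$ is at most $r \binom{m}{j} q^j \le r e^{\Lambda j}$. By H\"older's inequality and $1-1/p \le 1/\Lambda$,
\[
  \tr R_j \le \left( r e^{\Lambda j} \right)^{1-1/p} \cdot r w^{-j} \le r^2 (e/w)^j=r^2 \g^j.
\]
It remains to sum over $j>k$.
\end{proof}

\section{Large deviations under bounded independence}

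In this section, we prove Theorem \ref{thm: comparison}. We need two known results. The first one is the factorization theorem of \cite{FMPTW, GPT} with a normalization in the spirit of \cite{BDP}. We include its short proof.

\begin{lemma} \label{l: factorization}
Assume that the unit ball $B_X$ of a non-zero normed space $X$ is a spectrahedral shadow of size $N$, and let $r=N+1$. For any finite non-empty family of points $s_y \in B_X$, there are matrices $A(f) \in \PSD^r$, $f \in B_{X^*}$, and $B(y) \in \PSD^r$ such that
\[
  \tr A(f) B(y)=1-f(s_y), \qquad \tr A(f) \le 2, \qquad \tr B(y) \le r.
\]
\end{lemma}

\begin{proof}
Let $B_X=\pi(\PSD^N \cap \LL)$. Passing to the smallest face of $\PSD^N$ containing $\PSD^N \cap \LL$, we may assume that $\LL$ contains a positive definite matrix. For $f \in B_{X^*}$, the affine function $1-f \circ \pi$ is non-negative on $\PSD^N \cap \LL$. By semidefinite duality, it equals $\tr (A_f Y)+\beta_f$ for $Y \in \LL$, with some $A_f \succeq 0$ and $\beta_f \ge 0$. Choose $Y_y \in \PSD^N \cap \LL$ with $\pi(Y_y)=s_y$. The block diagonal matrices $A(f)=A_f \oplus \beta_f$ and $B(y)=Y_y \oplus 1$ satisfy the required identity.

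To normalize them, compress all matrices to the span of the ranges of the $B(y)$. Let $\bar{B}$ have the largest determinant in the convex hull of the $B(y)$; it is positive definite. Replace $B(y)$ by $\bar{B}^{-1/2} B(y) \bar{B}^{-1/2}$ and $A(f)$ by $\bar{B}^{1/2} A(f) \bar{B}^{1/2}$. Now the identity matrix maximizes the determinant. Differentiating $\det(I+\tau(B(y)-I))$ at $\tau=0$ gives $\tr B(y) \le \tr I \le r$. Since $I$ is a convex combination of the $B(y)$, we also have $\tr A(f) \le \max_y (1-f(s_y)) \le 2$. Finally, pad the matrices with zeros.
\end{proof}

The second result is a theorem of Bourgain \cite{Bo}, see \cite[Theorem 10.39]{OD}. There is an absolute constant $C_1 \ge 1$ such that any real function $u$ on any finite product probability space satisfies
\begin{equation} \label{eq: Bourgain}
  \| u^{\le k} \|_{L_8} \le C_1^k \norm{u}_{L_8}.
\end{equation}
It is important for us that $C_1$ does not depend on $q$. The same inequality holds for functions with values in a Euclidean space: apply it to $\langle u,g \rangle$, where $g$ is a standard Gaussian vector, and average the eighth powers over $g$.

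\begin{proof}[Proof of Theorem \ref{thm: comparison}]
We may assume that $t=1$ and $X \neq \{0\}$. Set $r=N+1$. The assumption on $k$ implies that $k \ge 2$ and $r, mq \le e^k$. Let
\[
  \Om=\{ z \in [q]^m \mid \norm{S(z)} \le 1 \}, \qquad \text{so that } \P(\Om^c) \le e^{-9k}.
\]

\emph{Step 1. The exceptional set.} Let $f \in B_{X^*}$ and $\psi=f \circ S$. The function $\psi$ has degree at most $1$, so it is a combination of at most $mq$ characters of the group $\mathbb{Z}_q^m$. Thus, $\norm{\psi}_{L_\infty}^2 \le e^k \norm{\psi}_{L_2}^2$. Since $|\psi| \le 1$ on $\Om$, we get $\norm{\psi}_{L_2}^2 \le 1+e^{-8k} \norm{\psi}_{L_2}^2$, and so $\norm{\psi}_{L_2}^2 \le 2$. Consequently,
\begin{equation} \label{eq: exceptional}
  \norm{\E S(y)} \le \sqrt{2}
  \qquad \text{and} \qquad
  \norm{(1-\psi) \mathbf{1}_{\Om^c}}_{L_2} \le 3e^{-4k}.
\end{equation}

\emph{Step 2. Smoothing the certificates.} Apply Lemma \ref{l: factorization} to the points $S(z)$, $z \in \Om$, and set $B(z)=0$ for $z \notin \Om$. Let $\g$ be a small absolute constant, to be fixed below, and let $\rho$ and $F$ be given by Corollary \ref{cor: tail}. For $f \in B_{X^*}$, define
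\[
  u_f=A(f)^{1/2} F, \qquad
  \ell_f(z)=T_\rho (1-\psi)(z)=1-f \big( \rho S(z)+(1-\rho) \E S(y) \big).
\]
Then
\[
  \norm{u_f}_{HS}^2=\tr \big( A(f) \, T_\rho B \big)=T_\rho \big( (1-\psi) \mathbf{1}_\Om \big).
\]
This shows that $\norm{u_f}_{HS}^2 \le 2$ at every point. Together with \eqref{eq: exceptional}, it also gives
\begin{equation} \label{eq: u and l}
  \big\| \norm{u_f}_{HS}^2-\ell_f \big\|_{L_2} \le 3e^{-4k}.
\end{equation}

\emph{Step 3. Truncation.} Let $P=F^{\le k}$ and $g_f=A(f)^{1/2} P=u_f^{\le k}$. By Corollary \ref{cor: tail} and \eqref{eq: Bourgain},
\[
  \norm{u_f-g_f}_{L_2}^2 \le 2r^2 \g^k \le 2 (e^2 \g)^k,
  \qquad
  \norm{u_f-g_f}_{L_8} \le 3 C_1^k.
\]
H\"older's inequality yields
\[
  \norm{u_f-g_f}_{L_4} \le \norm{u_f-g_f}_{L_2}^{1/3} \norm{u_f-g_f}_{L_8}^{2/3}
  \le \left( 162 \, (e^2 C_1^4 \g)^k \right)^{1/6}.
\]
Fix $\g$ so small that the right hand side is at most $e^{-4k}$ for all $k \ge 1$. Then
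\[
  \big\| \norm{g_f}_{HS}^2-\norm{u_f}_{HS}^2 \big\|_{L_2}
  \le \norm{u_f-g_f}_{L_4} \left( 2\sqrt{2}+\norm{u_f-g_f}_{L_4} \right) \le 4e^{-4k}.
\]
In view of \eqref{eq: u and l}, the function
\[
  E_f=\tr \big( A(f) PP^T \big)-\ell_f=\norm{g_f}_{HS}^2-\ell_f
\]
satisfies $\norm{E_f}_{L_2} \le 7e^{-4k}$.

\emph{Step 4. Changing the measure.} We have to control $E_f(\xi)$ for all $f$ at once. The matrix $P$ does not depend on $f$. Hence, all functions $E_f$ belong to one linear space $V$, spanned by the entries of $PP^T$ and the functions of degree at most $1$. The elements of $V$ have degree at most $2k$, and $\dim V \le r^2+mq \le 2e^{2k}$. Let $\{\phi_j\}$ be an orthonormal basis of $V$. By the Cauchy--Schwarz inequality and \eqref{eq: admissible},
\[
  \E \sup_{f \in B_{X^*}} E_f(\xi)^2 \le 49 e^{-8k} \sum_j \E \phi_j(\xi)^2 \le 196 \, e^{-6k} \le e^{-k}.
\]
Thus, with probability at least $1-e^{-k}$, we have $E_f(\xi) \le 1$ for all $f \in B_{X^*}$. Since $\norm{g_f}_{HS}^2 \ge 0$, on this event $\ell_f(\xi) \ge -1$ for all such $f$. This means that
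\[
  \norm{\rho S(\xi)+(1-\rho) \E S(y)} \le 2.
\]
By \eqref{eq: exceptional}, we conclude that $\norm{S(\xi)} \le 4/\rho=C \log (emq/k)$.
\end{proof}

We will use the theorem in the following form.

\begin{corollary} \label{cor: criterion}
Let $K$ be the unit ball of a norm $\norm{\cdot}$ on $\R^{m \times q}$, and let $\log(2N+mq) \le k \le m$. Assume that
\[
  \P ( \norm{v_y}>t ) \le e^{-9k},
\]
and that some $k$-admissible vector $\xi$ satisfies $\norm{v_\xi} \ge m$ almost surely. Then
\[
  d_N(K) \ge \frac{cm}{t \log (emq/k)}.
\]
\end{corollary}

\begin{proof}
Let $K \subset Q \subset dK+v$, where $Q$ is a compact shadow of size $N$. The symmetric body $(Q-Q)/(2d)$ is a shadow of size $2N$, and its norm $\norm{\cdot}'$ satisfies $\norm{x} \le \norm{x}' \le d \norm{x}$. Apply Theorem \ref{thm: comparison} to this norm, with $S(z)=v_z$ and with $dt$ in place of $t$. With positive probability,
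\[
  m \le \norm{v_\xi}' \le C dt \log (emq/k). \qedhere
\]
\end{proof}

\section{Distance from an explicit polytope to spectrahedral shadows}

The first assumption of Corollary \ref{cor: criterion} is verified by the union bound. A fixed word agrees with $y$ in at least $a$ coordinates with probability at most $\binom{m}{a} q^{-a} \le (em/(aq))^a$. Hence, for any $\CC \subset [q]^m$ and any integer $a \ge e^2 m/q$,
\begin{equation} \label{eq: union}
  \P \left( \norm{v_y}_{\CC} \ge a \right) \le |\CC| \, e^{-a}.
\end{equation}

Let $q$ be a prime and $1 \le s \le m$. Define $\CC(q,m,s)$ as the set of all $\s \in \F_q^m$ for which there exist $b_0 \etc b_{s-1} \in \F_q$ with
\[
  \s_{i+s}=\sum_{j=0}^{s-1} b_j \s_{i+j}, \qquad 1 \le i \le m-s.
\]
Such a sequence is determined by the coefficients $b_j$ and its first $s$ terms, so $|\CC(q,m,s)| \le q^{2s}$. This set contains all constant sequences, and therefore \eqref{eq: code norm} is indeed a norm. The following lemma is the powering construction of Alon, Goldreich, H{\aa}stad and Peralta \cite{AGHP}.

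\begin{lemma} \label{l: small bias}
If $2k \le m$ and $q^s \ge m (emq/(2k))^{2k}$, then there is a $k$-admissible vector with values in $\CC(q,m,s)$.
\end{lemma}

\begin{proof}
Let $\l,\beta$ be independent uniform elements of $\F_{q^s}$, and set $\xi_i=\mathrm{Tr}(\l \beta^{i-1})$, where $\mathrm{Tr}: \F_{q^s} \to \F_q$ is the field trace. The element $\beta$ is a root of a monic polynomial of degree $s$ over $\F_q$, so $\xi \in \CC(q,m,s)$.

For $h \in \F_q^m$, let $\omega_h(z)=\exp(2\pi \mathrm{i} \sum_i h_i z_i/q)$. Given $\beta$, the sum $\sum_i h_i \xi_i=\mathrm{Tr}(\l \sum_i h_i \beta^{i-1})$ is uniform in $\F_q$ unless $\sum_i h_i \beta^{i-1}=0$. For $h \neq 0$, this equation has fewer than $m$ roots. Thus, $|\E \omega_h(\xi)| \le m q^{-s}$.

A function of degree at most $2k$ has the form $\phi=\sum_h \phi_h \omega_h$, where $h$ runs over the vectors with at most $2k$ non-zero coordinates. Their number $M$ does not exceed $(emq/(2k))^{2k}$. Therefore,
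\[
  \E |\phi(\xi)|^2 \le \sum_h |\phi_h|^2+m q^{-s} \Big( \sum_h |\phi_h| \Big)^2
  \le (1+m q^{-s} M) \norm{\phi}_{L_2}^2 \le 2 \norm{\phi}_{L_2}^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: explicit}]
Set $k=\lceil \log (3N) \rceil$ and $u=n/k$. Then $u$ is equivalent to $n/\log N$ up to absolute constants. If $u$ is bounded by an absolute constant, any body satisfies the required estimate with a small $c$, and we take the cube. So, assume that $u$ is large. Let $q$ be the largest prime not exceeding $\sqrt{u/\log u}$, and let
\[
  m=\lfloor n/q \rfloor, \qquad s=9k, \qquad \CC=\CC(q,m,s).
\]
By Bertrand's postulate, $q \ge \frac12 \sqrt{u/\log u} \ge u^{1/3}$. Hence,
\[
  m \ge \tfrac12 k \sqrt{u \log u} \ge s, \qquad \frac{m}{q} \le 4k \log u, \qquad \frac{mq}{k} \le u.
\]
Also, $2N+mq \le 3N \le e^k$.

Let $K_0$ be the unit ball of $\norm{\cdot}_{\CC}$. It is an unconditional polytope of dimension $mq \le n$. Since
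\[
  m \left( \frac{emq}{2k} \right)^{2k} \le \left( \frac{e^3 u^2}{4} \right)^k \le u^{3k} \le q^s,
\]
Lemma \ref{l: small bias} provides a $k$-admissible vector $\xi \in \CC$, and $\norm{v_\xi}_{\CC}=m$.

Set $t=\lceil 30 k \log u \rceil$, so that $t \ge e^2 m/q$. We have $|\CC| \le q^{18k} \le u^{9k}$, and \eqref{eq: union} gives
\[
  \P \left( \norm{v_y}_{\CC} \ge t \right) \le u^{-21k} \le e^{-9k}.
\]
By Corollary \ref{cor: criterion},
\[
  d_N(K_0) \ge \frac{cm}{t \log (eu)} \ge c' \frac{\sqrt{u}}{\log^{3/2} u}.
\]
According to \eqref{eq: product}, the polytope $K=K_0 \times [-1,1]^{n-mq}$ satisfies the same bound.
\end{proof}

\begin{remark}
At the cost of one more logarithm, a single polytope serves all $N \ge n$. Let $n$ be large. For $j \ge 1$ with $2^j \le n/\log n$, let $K_j$ be the polytope of Theorem \ref{thm: explicit} for the dimension $\lfloor n/(2j^2) \rfloor$ and the size $N_j=\lceil \exp(n/2^j) \rceil$. Let $K \subset \R^n$ be the product of all $K_j$ and a cube. For $n \le N \le N_1$, take the largest $j$ with $N \le N_j$. Then $2^j$ is equivalent to $n/\log N$, and $d_N(K) \ge d_{N_j}(K_j) \ge c \, 2^{j/2} j^{-5/2}$. So, $K$ satisfies the estimate of Theorem \ref{thm: explicit} for all $N \ge n$, with $5/2$ in place of $3/2$.
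\end{remark}

\section{Bodies with an efficient membership oracle}

In this section, we prove Theorem \ref{thm: oracle}. The random bodies of \cite{Ru} contain a Euclidean ball, which is added there for technical reasons. Adding a Euclidean term to \eqref{eq: code norm} has a computational meaning: only the codewords which are strongly correlated with $x$ remain relevant, and these can be found by list decoding.

We use the following facts about algebraic geometry codes. Let $\ell \ge 8$ be a power of $2$, let $q=\ell^2$, and let $b=\ell^j$ with $j \ge 1$.

\begin{enumerate}
\item[(a)] There is a function field over $\F_q$ of genus $g \le b$ with at least $m+1$ rational places $P_0 \etc P_m$, where $m=(\ell-1) b$ \cite{GaS}.
\item[(b)] Let $D=3b$, and let $\CC \subset \F_q^m$ consist of the values at $P_1 \etc P_m$ of the functions in the Riemann--Roch space $L(DP_0)$. Then $\CC$ is a linear code of dimension at most $D+1$ containing the constants. Its dual code has minimum distance at least $D-2g+2>b$ \cite[Section 2.2]{St}. Consequently, the coordinates of a uniformly random codeword are uniform and $b$-wise independent.
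\item[(c)] The code $\CC$ has a description of size polynomial in $m$ and $q$, given which the following can be done in polynomial time. For a non-zero matrix $W \in \R^{m \times q}$ with non-negative rational entries, list all $\s \in \CC$ such that
\[
  \sum_{i=1}^m W_{i,\s_i} \ge \sqrt{D} \norm{W}_{HS}+\max_{i,a} W_{i,a}.
\]
This is the weighted Guruswami--Sudan algorithm, see \cite{GuS} and \cite[Chapter 6]{Gu}.
\end{enumerate}

Define an unconditional norm on $\R^{m \times q}$ by
\[
  \norm{x}=\max \left( \norm{x}_{\CC}, \ 2\sqrt{D} \norm{x}_{HS} \right),
\]
and denote its unit ball by $K_{\ell,j}$. Set $k=b/4$. The dimension of this body is
\[
  n_j=mq=(\ell-1) \ell^{j+2} \le 4 \ell^3 k.
\]

\begin{proposition} \label{prop: decodable}
The bodies $K_{\ell,j}$ have an efficient oracle. If $\ell$ exceeds an absolute constant, then for all $j \ge 1$ and $N \le e^k/4$,
\[
  d_N(K_{\ell,j}) \ge \frac{c \sqrt{\ell}}{\log \ell}.
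\]
\end{proposition}

\begin{proof}
Let $x \neq 0$ be rational. To decide whether $\norm{x} \le 1$, first check that $4D \norm{x}_{HS}^2 \le 1$. If this holds, then any $\s \in \CC$ with $\sum_i |x_{i,\s_i}|>1$ satisfies the inequality in (c) for $W_{i,a}=|x_{i,a}|$. So, it is enough to test the codewords in the list.

To estimate the distance, we check the assumptions of Corollary \ref{cor: criterion}. Since $\ell \le 4k$, we have $mq \le 256 k^4 \le e^k/2$ for large $\ell$. Thus, $\log(2N+mq) \le k \le m$. By (b), a uniformly random codeword $\xi$ is $k$-admissible, and $\norm{v_\xi} \ge m$. Set
\[
  t=2\sqrt{Dm}=2b \sqrt{3(\ell-1)}.
\]
Then $\norm{v_y}=\max(\norm{v_y}_{\CC},t)$ and $t \ge e^2 m/q$. Also, $\log |\CC| \le 8b \log \ell$. For large $\ell$, inequality \eqref{eq: union} gives
\[
  \P(\norm{v_y}>t) \le \exp (8b \log \ell-t) \le e^{-9k}.
\]
It remains to note that $m/t \ge c\sqrt{\ell}$ and $emq/k \le 4e\ell^3$.
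\end{proof}

For non-symmetric bodies, a constant lower bound can be amplified by taking a join.

\begin{lemma} \label{l: join}
Let $K_0$ be the unit ball of a norm $\norm{\cdot}$ on $\R^{n_0}$, and assume that $d_N(K_0) \ge 2$. For $L \ge 1$, consider the convex body
\[
  K_1=\Big\{ (\l,x_1 \etc x_L) \in \R^L \times (\R^{n_0})^L \ \Big| \
  \sum_{a=1}^L \l_a=1, \ \norm{x_a} \le \l_a \text{ for all } a \Big\}
\]
in the hyperplane $\sum_a \l_a=1$, which has dimension $L(n_0+1)-1$. Then $d_N(K_1) \ge L+1$.
\end{lemma}

\begin{proof}
Let $K_1 \subset Q \subset dK_1+v$, where $Q$ is a compact shadow of size $N$, and all three sets lie in this hyperplane. Write $v=(-\mu,v_1 \etc v_L)$. Then $\sum_a \mu_a=d-1$, and every point of $dK_1+v$ satisfies
\[
  \norm{x_a-v_a} \le \l_a+\mu_a, \qquad a=1 \etc L.
\]
The set $Q_a=\{ x_a \mid (\l,x_1 \etc x_L) \in Q, \ \l_a=1 \}$ is a compact shadow of size $N$, and
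\[
  K_0 \subset Q_a \subset (1+\mu_a) K_0+v_a.
\]
Hence, $\mu_a \ge 1$ for every $a$, and so $d \ge L+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: oracle}]
(1) Choose $\ell$ so that the bound of Proposition \ref{prop: decodable} is at least $d$. For large $n$, let $j$ be the largest index with $n_j \le n$. Then $n<\ell n_j \le 4\ell^4 k$. With $c(d)=1/(8\ell^4)$, the inequality $N \le \exp(c(d) n)$ implies $N \le e^{k/2} \le e^k/4$. By \eqref{eq: product}, the product of $K_{\ell,j}$ and a cube has the required properties.

(2) Fix an absolute constant $\ell$ for which the bound of Proposition \ref{prop: decodable} is at least $2$. Let $j \ge 1$ be the smallest index such that $k=\ell^j/4$ satisfies $e^k \ge 4N$. Then $n_j+1 \le C \log N$. Set $L=\lfloor n/(n_j+1) \rfloor$. If $L=0$, then $n \le C \log N$, and we take the cube. Otherwise, apply Lemma \ref{l: join} to $K_0=K_{\ell,j}$, identify $K_1$ with a full-dimensional body by dropping the coordinate $\l_L$, and let $K \subset \R^n$ be the product of $K_1$ and a cube. Then
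\[
  d_N(K) \ge L+1 \ge \frac{n}{n_j+1} \ge \frac{cn}{\log N}.
\]
Membership in $K$ reduces to linear constraints and at most $L \le n$ calls to the oracle for $K_{\ell,j}$, whose dimension is at most $n$.
\end{proof}

\begin{remark}
The proof of part (1) gives $c(d) \ge c \, (d \log d)^{-8}$, which is weaker than the dependence on $d$ in Theorem \ref{thm: explicit}. We do not know whether a symmetric body with an efficient oracle can satisfy the estimate of that theorem.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad, R. Peralta, \emph{Simple constructions of almost $k$-wise independent random variables}, Random Structures Algorithms 3 (1992).

\bibitem{Ba} A. Barvinok, \emph{Thrifty approximations of convex bodies by polytopes}, Int. Math. Res. Not. (2014).

\bibitem{BV} A. Barvinok, E. Veomett, \emph{The computational complexity of convex bodies}, Contemp. Math. 453 (2008); arXiv:math/0610325.

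\bibitem{Bo} J. Bourgain, \emph{Walsh subspaces of $L^p$ product spaces}, S\'eminaire d'Analyse Fonctionnelle, \'Ecole Polytechnique, 1979--1980.

\bibitem{BFPS} G. Braun, S. Fiorini, S. Pokutta, D. Steurer, \emph{Approximation limits of linear programs (beyond hierarchies)}, Math. Oper. Res. 40 (2015).

\bibitem{BM} M. Braverman, A. Moitra, \emph{An information complexity approach to extended formulations}, STOC 2013.

\bibitem{BCH} S. Brazitikos, G. Chasapis, L. Hioni, \emph{Random approximation and the vertex index of convex bodies}, Arch. Math. 108 (2017).

\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math. Program. 153 (2015).

\bibitem{BHJK} R.-D. Buhai, J.-T. Hsieh, A. Jain, P. K. Kothari, \emph{The quasi-polynomial low-degree conjecture is false}, preprint, 2025.

\bibitem{FMPTW} S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, R. de Wolf, \emph{Exponential lower bounds for polytopes in combinatorial optimization}, J. ACM 62 (2015).

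\bibitem{GaS} A. Garcia, H. Stichtenoth, \emph{On the asymptotic behaviour of some towers of function fields over finite fields}, J. Number Theory 61 (1996).

\bibitem{GJW} M. G\"o\"os, R. Jain, T. Watson, \emph{Extension complexity of independent set polytopes}, SIAM J. Comput. 47 (2018).

\bibitem{GPT} J. Gouveia, P. A. Parrilo, R. R. Thomas, \emph{Lifts of convex sets and cone factorizations}, Math. Oper. Res. 38 (2013).

\bibitem{Gu} V. Guruswami, \emph{List decoding of error-correcting codes}, Lecture Notes in Computer Science 3282, Springer, 2004.

\bibitem{GuS} V. Guruswami, M. Sudan, \emph{On representations of algebraic-geometry codes}, IEEE Trans. Inform. Theory 47 (2001).

\bibitem{HW} J. Holmgren, A. S. Wein, \emph{Counterexamples to the low-degree conjecture}, ITCS 2021.

\bibitem{HKP} S. B. Hopkins, P. K. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer, \emph{The power of sum-of-squares for detecting hidden structures}, FOCS 2017.

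\bibitem{HR} H. Huang, M. Rudelson, \emph{Hardness of approximation of centered convex bodies by polytopes}, arXiv:2602.23034.

\bibitem{KL} P. K. Kothari, A. D. Lin, \emph{Exponential lower bounds on semidefinite programming relaxations for CSPs}, arXiv:2612.02300.

\bibitem{LRS} J. R. Lee, P. Raghavendra, D. Steurer, \emph{Lower bounds on the size of semidefinite programming relaxations}, STOC 2015; arXiv:1411.6317.

\bibitem{LRT} A. E. Litvak, M. Rudelson, N. Tomczak-Jaegermann, \emph{On approximation by projections of polytopes with few facets}, Israel J. Math. 203 (2014).

\bibitem{Na} M. Nasz\'odi, \emph{Approximating a convex body by a polytope using the epsilon-net theorem}, Discrete Comput. Geom. 61 (2019).

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.

\bibitem{OAI} OpenAI, \emph{Exponential PSD rank of positively shifted matching matrices}, preprint, 2026, github.com/openai/math.

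\bibitem{Ro} T. Rothvoss, \emph{The matching polytope has exponential extension complexity}, J. ACM 64 (2017).

\bibitem{Ru} M. Rudelson, \emph{On the complexity of the set of unconditional convex bodies}, arXiv:1410.0092.

\bibitem{St} H. Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Springer, 2009.

\bibitem{Ya} M. Yannakakis, \emph{Expressing combinatorial optimization problems by linear programs}, J. Comput. System Sci. 43 (1991).

\end{thebibliography}

\end{document}
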